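\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Nb}{\mathbb{N}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\ebf}{\mathbf{e}}
\newcommand{\bt}{{\boldsymbol\tau}}
\newcommand{\tV}{\tilde V}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Mp}{\mathrm{Mp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\GSpin}{\mathrm{GSpin}}
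\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ab}{\mathrm{ab}}

\begin{document}
\title[Algebraicity of higher Green functions]{A direct proof of the algebraicity of higher Green functions at CM points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Li's theorems on the values of higher Green functions at a CM point, which concern a conjecture of Gross and Zagier. Each value is expressed through pluriharmonic theta lifts on an auxiliary Shimura variety, and hence through rational functions on that variety. No formula for an average of CM values is needed. The argument therefore applies to all discriminants and all CM fields, and it also proves Li's conjecture for orthogonal Shimura varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By complex multiplication, the Green function $\log|j(z_1)-j(z_2)|^2$ of the modular curve is the logarithm of an algebraic number at every pair of inequivalent CM points. Gross and Zagier predicted similar behavior for certain Green functions with non-zero Laplace eigenvalue, although these are not logarithms of modular functions.

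\subsection{Conjecture and Results}\label{subsec:results}
Fix an integer $r\ge1$. To a weakly holomorphic form $f=\sum_m c(m)q^m\in M^!_{-2r}$ on $\SL_2(\Zb)$ one attaches the higher Green function
\[
G_{r+1,f}(z_1,z_2):=-2\sum_{m\ge1}c(-m)m^r\sum_{\substack{\gamma\in M_2(\Zb)\\ \det\gamma=m}}
\mathcal Q_r\left(1+\frac{|z_1-\gamma z_2|^2}{2\Im(z_1)\Im(\gamma z_2)}\right),
\]
where $\mathcal Q_r$ is the Legendre function of the second kind. It is defined away from the Hecke correspondences $T_m$ with $c(-m)\neq0$. The conjecture of \cite[\S V.4]{GZ86} and \cite[\S V.1]{GKZ87} concerns its CM values.

\begin{thm}\label{thm:GZ}
Let $f\in M^!_{-2r}$ have rational Fourier coefficients, and let $d_1,d_2<0$ be discriminants. Put $E=\Qb(\sqrt{d_1},\sqrt{d_2})$, and let $H$ be the compositum of the ring class fields of discriminants $d_1$ and $d_2$. There is $\kappa\in\Nb$, depending only on $d_1,d_2,r,f$, with the following property. To each pair of CM points $(z_1,z_2)$ of discriminants $(d_1,d_2)$ at which $G_{r+1,f}$ is defined, one can attach $\alpha(z_1,z_2)\in H^\times$ so that
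\[
(d_1d_2)^{r/2}G_{r+1,f}(z_1,z_2)=\frac1\kappa\log|\alpha(z_1,z_2)|,\qquad
\alpha(z_1^\sigma,z_2^\sigma)=\sigma(\alpha(z_1,z_2))
\]
for all $\sigma\in\Gal(H/E)$.
\end{thm}

This is Theorem 1.1 of Li \cite{Li23}, who assumes for odd $r$ that one $d_i$ is fundamental. Bruinier, Li and Yang \cite{BLY} removed that assumption. Before these works, the case $\Qb(\sqrt{d_1})=\Qb(\sqrt{d_2})$ was treated conditionally by Zhang \cite{Zhang97}, and analytically by Viazovska \cite{Via11} and by Bruinier, Ehlen and Yang \cite{BEY21}. Averaged versions are in \cite{GKZ87,Li22,BEY21}. For $r=1$ there are also geometric approaches, due to Mellit \cite{Mellit08}, Brown and Fonseca \cite{BrFo}, and Doran and Kerr \cite{DK}.

As in \cite{BEY21,Li23}, we work with a general orthogonal group. Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$ with $n\geq 1$. Let $L\subset V$ be an even lattice with dual $L'$, and let
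\[
f=\sum_{m,\ \mu\in L'/L}c(m,\mu)q^m\phi_\mu\in M^!_{1-n/2-2r,\bar\rho_L}
\]
have rational coefficients. For a negative plane $z\subset V_\Rb$ and $h\in\SO_V(\hat\Qb)$, the higher Green function is
\begin{equation}\label{eq:green}
\Phi^r_L(z,h,f):=\sum_{\substack{\lambda\in V\cap h\hat L'\\ Q(\lambda)>0}}
c(-Q(\lambda),h^{-1}\lambda)\,Q(\lambda)^r\,
\mathcal G\left(\frac{Q(\lambda)}{Q(\lambda_{z^\perp})}\right),
\end{equation}
where $\mathcal G(x)=\frac{2\,r!\,\Gamma(n/2+r)}{\Gamma(n/2+2r+1)}\,x^{n/2+r}\,{}_2F_1(\frac n2+r,r+1;\frac n2+2r+1;x)$.

Let $F\subset\Rb$ be a totally real field of degree $d$. Let $(W,Q_F)$ be a binary quadratic space over $F$ that is negative definite at the given embedding and positive definite at the others. Its even Clifford algebra is a CM field $E$. Suppose that
\[
V=V_0\oplus W
\]
is an orthogonal decomposition with $Q|_W=\tr_{F/\Qb}Q_F$. Then $z_0:=W\otimes_F\Rb$ is a negative plane in $V_\Rb$, and $V\cap z_0^\perp=V_0$. We orient $z_0$, which fixes an embedding $E\subset\Cb$. A finite idele $h\in\hat E^\times=\GSpin_W(\hat F)$ acts on $\hat W$ by $h/\bar h$ and trivially on $\hat V_0$. Class field theory attaches to it an element $\sigma_h\in\Gal(E^\ab/E)$. Up to orientation, which \eqref{eq:green} ignores, the pairs $(z_0,h)$ give all the CM points attached to $W$. The series \eqref{eq:green} is defined at these points precisely when
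\begin{equation}\label{eq:proper}
c(-Q(y),y)=0\quad\text{for all non-zero }y\in V_0\cap L'.
\end{equation}

\begin{thm}\label{thm:main}
Assume \eqref{eq:proper}, and let $\omega_1,\dots,\omega_d$ be a $\Qb$-basis of $F$. There are $\kappa\in\Nb$ and non-zero $\alpha_1,\dots,\alpha_d\in E^\ab$ such that
\[
\Phi^r_L(z_0,h,f)=\frac1\kappa\sum_{i=1}^d\omega_i\log|\sigma_h(\alpha_i)|
\qquad\text{for all }h\in\hat E^\times .
\]
If $n=d=2$ and $F=\Qb(\sqrt{D_F})$, a single term with $\omega_1=D_F^{r/2}$ suffices.
\end{thm}

This is Conjecture 1.6 of \cite{Li23}. To our knowledge it was previously proved only for $d=1$ \cite{BEY21}, for biquadratic $E$ \cite{BLY}, and in the quartic cases of \cite[Theorem 1.7]{Li23}.

The terms of \eqref{eq:green} with $\lambda\in V_0$ do not depend on $h\in\hat E^\times$. So the difference of two CM values makes sense even if \eqref{eq:proper} fails. We recover Li's theorem on such differences \cite[Theorem 1.3 and Remark 1.5]{Li23} as a consequence of Theorem \ref{thm:main}.

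\begin{thm}\label{thm:diff}
Whether or not \eqref{eq:proper} holds, there are $\kappa\in\Nb$ and non-zero $\alpha_i\in E^\ab$ such that
\[
\Phi^r_L(z_0,h,f)-\Phi^r_L(z_0,h',f)=\frac1\kappa\sum_{i=1}^d\omega_i\log\left|\frac{\sigma_{h}(\alpha_i)}{\sigma_{h'}(\alpha_i)}\right|
\qquad\text{for all }h,h'\in\hat E^\times.
\]
If $n=d=2$, a single term with $\omega_1=D_F^{r/2}$ suffices.
\end{thm}

\begin{rmk}
We normalize $\sigma_h$ so that (S4) in section \ref{subsec:shimura} holds. For the inverse normalization, replace $\alpha_i$ by $\bar\alpha_i$. This works because $|\sigma_h^{-1}(\bar\alpha_i)|=|\sigma_{1/\bar h}(\alpha_i)|$, and $1/\bar h$ acts on $\hat V$ as $h$ does.
\end{rmk}

\subsection{General Proof Strategy}
A CM value of $\Phi^r_L$ is the integral of $f$ against a derivative of a theta function. Borcherds' embedding trick \cite[\S8]{Bor98} multiplies and divides such an integrand by a difference of theta series of Niemeier lattices. For $d=1$ this leads to CM values of Borcherds products \cite{Via11,BEY21}.

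For $d\ge2$, the existing proofs have two halves. The first, in \cite{Li23}, treats differences of CM values. It constructs real-analytic Hilbert modular forms from a vanishing theorem on toroidal compactifications. It relates their coefficients to Bruinier's lift of Whittaker forms \cite{Br12}, and it carries out the division by a partition of unity built from Hilbert Eisenstein series. That lift is the logarithm of an algebraic modular form only up to a locally constant function, which is why differences are taken. The second half evaluates an average of CM values by separate methods \cite{GKZ87,BEY21,BLY}.

We keep two of Li's ideas. One is to enlarge $W$ to an $F$-space $Y=W\oplus U$ by means of differences of theta series from one genus. The other is to apply a Rankin--Cohen operator to a quotient by such theta series. None of the constructions in the previous paragraph is needed, and we use no result of \cite{Li23} or \cite{BLY}.

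\subsection{Ideas}
Three changes account for the simplification.

\begin{itemize}
\item \emph{Use only the diagonal $\SL_2(\Zb)$.} Then lattices in $U$ need not be modules over the integers of $F$, and we can take sums of Niemeier lattices. One alternating sum $\vartheta$ of their theta series restricts to a power of $\Delta$ on the diagonal, so we can simply divide by it (Lemma \ref{lemma:lattice}).

\item \emph{Apply the Rankin--Cohen operator to the theta kernel of $Y$ itself.} The integral over the modular curve is then a function on the Shimura variety of $Y$. By Stokes' theorem it is pluriharmonic, so up to a locally constant function it is a multiple of the logarithm of a rational function (Proposition \ref{prop:rational}). This adapts the $dd^c$ argument of Bruinier and Funke \cite{BF04}, and Bruinier's use of it to construct Borcherds products \cite{Br12}.

\item \emph{Choose the lattices in one orbit of $\Spin_U(\hat F)$.} This group preserves each connected component of the Shimura variety. The alternating sum in $\vartheta$ therefore cancels the locally constant function, and no second half is required.
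\end{itemize}

The CM point may lie on the divisor of the resulting rational function. We deal with this by approaching it along a Shimura curve (Proposition \ref{prop:CM}).

\subsection{Outlook and Organization}
Our argument gives no bound for $\kappa$. Nor does it give the prime factorizations that \cite{Li22,BLY} obtain for averages.

Sections \ref{sec:prelim} and \ref{sec:func} state the standard results we use and construct the lattices and kernels. These results are strong approximation, Poisson summation, the basic theory of canonical models and special divisors, the theorems of Kazhdan and Baily--Borel, and the expression of \eqref{eq:green} as a theta integral. Section \ref{sec:lift} contains the main argument, and section \ref{sec:pfs} deduces the three theorems.

\section{Preliminary}\label{sec:prelim}

The data $V,L,f,F,W$ are fixed as in section \ref{subsec:results}. The real embeddings of $F$ are written $m\mapsto m^{(j)}$ for $1\le j\le d$, with $m^{(1)}=m$. A quadratic space over $F$ with form $Q_F$ is also viewed as a rational one with form $Q=\tr_{F/\Qb}Q_F$. We put $(x,y)=Q(x+y)-Q(x)-Q(y)$. A hat denotes $\otimes\hat\Zb$. We write $\ebf(x)=e^{2\pi ix}$, $\tau=u+iv\in\Hb$ and $q=\ebf(\tau)$. Finally, $\Fc_T$ is the part $v\le T$ of the standard fundamental domain of $\SL_2(\Zb)$.

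\subsection{Modular Forms and Differential Operators}
Let $\rho_L$ be the Weil representation of $\Mp_2(\Zb)$ on $\Cb[L'/L]$, and let $\langle\cdot,\cdot\rangle$ be the bilinear form for which the basis $(\phi_\mu)$ is orthonormal. The group acts diagonally on $\bt=(\tau_0,\dots,\tau_d)\in\Hb^{d+1}$. We put $v_j=\Im(\tau_j)$, and write $A|_\Hb$ for the restriction of a function $A$ to the diagonal. A smooth $\Cb[L'/L]$-valued function $A$, defined near the diagonal, has \emph{weight} $(k_0,\dots,k_d)$ if
\[
A(\gamma\bt)=\prod_{j=0}^dJ(\gamma,\tau_j)^{k_j}\,\rho_L(\gamma)A(\bt)\qquad\text{for all }\gamma\in\Mp_2(\Zb).
\]
Here $J$ is the usual automorphy factor. For scalar functions we omit $\rho_L$. If the right side carries the extra factor $\overline{J(\gamma,\tau_1)}^{\,2}$, we say that $A\,d\bar\tau_1$ has this weight.

Put $D_j=(2\pi i)^{-1}\partial_{\tau_j}$ and $D=D_0+\dots+D_d$. On $\Hb$ we also write $D=(2\pi i)^{-1}\partial_\tau$. For $1\le j\le d$ define
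\begin{equation}\label{eq:RC}
\Cc_jA:=\sum_{s=0}^r(-1)^s\binom rs\binom{n/2+r-1}{s}\bigl(D_j^s(D-D_j)^{r-s}A\bigr)\big|_\Hb .
\end{equation}
This amounts to setting all variables other than $\tau_j$ equal, and then applying the $r$-th Rankin--Cohen operator for the weights $(1,n/2)$. By the covariance of that operator \cite[\S5.2]{Zagier},
\begin{equation}\label{eq:cov}
\Cc_j\text{ sends weight }(\tfrac n2+1-d,1,\dots,1)\text{ to weight }\tfrac n2+1+2r.
\end{equation}
Covariance is an identity between holomorphic differential operators. It therefore applies to smooth functions, and antiholomorphic factors pass through $\Cc_j$.

\subsection{Quadratic Space and Shimura Variety}\label{subsec:shimura}
Let $U\ne0$ be a totally positive definite $F$-space. Put $Y=W\oplus U$ and $\Gb=\Res_{F/\Qb}\GSpin_Y$. Let $\Db$ be the space of oriented negative planes in $Y\otimes_F\Rb$. Its points correspond to the isotropic lines $\Cb Z\subset Y\otimes_F\Cb$ with $(Z,\bar Z)<0$. It has two contractible components $\Db^\pm$ and contains $z_0$. For a sufficiently small compact open subgroup $K\subset\Gb(\hat\Qb)$, the Shimura variety
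\[
X_K=\Gb(\Qb)\backslash\Db\times\Gb(\hat\Qb)/K
\]
is a finite disjoint union of quotients $\Gamma\backslash\Db^+$ by torsion-free arithmetic lattices $\Gamma\subset\SO(\dim_FU,2)$. We use the following facts. For the first four see \cite{Deligne} and \cite[\S\S1--5]{Kudla97}.

\begin{enumerate}
\item[(S1)] $X_K$ has a smooth canonical model over $F$. Right translations, and the maps induced by inclusions $W\oplus U'\subset W\oplus U$, are defined over $F$.
\item[(S2)] For $s\in\Spin_Y(\hat F)$, the points $[z,g]$ and $[z,gs]$ lie on the same component.
\item[(S3)] Let $m\in F$ be totally positive, and let $\varphi$ be a $K$-invariant, $\Zb$-valued Schwartz function on $\hat Y$. The divisors $\sum_{x\in Y,\,Q_F(x)=m}\varphi(g^{-1}x)\{z:z\perp x\}$ on $\Db\times\{g\}$ descend to an algebraic divisor $Z(m,\varphi)$ on $X_K$, defined over $F$.
\item[(S4)] The point $[z_0,1]$ is defined over $E^\ab$, and $\sigma_h[z_0,1]=[z_0,h]$ for $h\in\hat E^\times$.
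\item[(S5)] Suppose $\dim_FU\ge3$. Then each $\Gamma$ has finite abelianization. Meromorphic functions on $\Gamma\backslash\Db^+$ are rational, and holomorphic ones are constant.
\end{enumerate}
The first part of (S5) follows from Kazhdan's property (T) \cite[Chapter 1]{BHV}. The second holds because the Baily--Borel compactification \cite{BB} is normal and projective, with boundary empty or of codimension at least $2$.

\subsection{Unimodular Lattice}
From now on $U=F^{48}$ with $Q_F(x)=\frac12\sum x_i^2$.

\begin{lemma}\label{lemma:lattice}
There are an even unimodular $\Zb$-lattice $P\subset(U,Q)$ and commuting elements $s_1,\dots,s_{2d}\in\Spin_U(\hat F)$ with the following property. For $I\subset\{1,\dots,2d\}$ put $s_I=\prod_{i\in I}s_i$ and $P_I=U\cap s_I\hat P$. Then
\[
\sum_I(-1)^{|I|}\sum_{x\in P_I}q^{Q(x)}=(720\,\Delta(\tau))^{2d},
\]
where $\Delta$ is the normalized cusp form of weight $12$.
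\end{lemma}

\begin{proof}
Fix a prime $p$ that splits completely in $F$. Let $A=\Qb^{24}$ with the form $\frac12\sum x_i^2$, and let $\Lambda_0=E_8^3\subset A$. The positive definite even unimodular lattices of rank $24$ form one spinor genus, and $A_p=A\otimes\Qb_p$ is isotropic. So by strong approximation \cite[\S\S102--106]{OMeara}, there is $s\in\Spin_A(\Qb_p)$ such that $\Lambda_1=A\cap s\hat\Lambda_0$ is a Leech lattice. The theta series of $\Lambda_0$ and $\Lambda_1$ differ by $720\Delta$. Let $\Lambda_I\subset A^{2d}$ be the direct sum with $\Lambda_1$ in the places $i\in I$ and $\Lambda_0$ in the others. The alternating sum of the theta series of the $\Lambda_I$ is $(720\Delta)^{2d}$. It remains to place these lattices suitably in $U$.

Diagonalizing the trace form of $F$ shows that $U=(A\otimes F)^2$ is a sum of $2d$ copies of $A$, each scaled by a positive rational number. By the four squares theorem, each scaled copy is isometric to $A$. Hence there is a rational isometry $\iota:A^{2d}\to U$. The splitting $F\otimes\Qb_p=\Qb_p^d$ gives a second isometry $\iota_p:A_p^{2d}\to U\otimes\Qb_p$. It identifies $\Spin_A(\Qb_p)^{2d}$ with a subgroup of $\Spin_U(F\otimes\Qb_p)$. Let $s_i$ be the copy of $s$ in the $i$-th factor.

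Orthogonal groups are generated by reflections, so $\mathrm O(A^{2d})$ is dense in $\mathrm O(A_p^{2d})$. We may therefore choose $\iota$ so that $\iota_p^{-1}\iota$ stabilizes every $\Lambda_I\otimes\Zb_p$. Put $P=\iota(\Lambda_\emptyset)$. Then $P_I$ and $\iota(\Lambda_I)$ agree at $p$, and both agree with $P$ at all other primes. Thus $P_I=\iota(\Lambda_I)$.
\end{proof}

\section{Functions}\label{sec:func}

\subsection{Theta Functions}
Put $\tV=V\oplus U=V_0\oplus Y$, and let $\Gb$ act trivially on $V_0$. The real space $\tV_\Rb$ is the orthogonal sum of $V_0\otimes\Rb$ and the $d$ real completions of $Y$. Accordingly $Q=Q_0+\dots+Q_d$, where
\[
Q_0(y+x)=Q(y),\qquad Q_j(y+x)=Q_F(x)^{(j)}\qquad(y\in V_0,\ x\in Y,\ j\ge1).
\]
For $\lambda\in\tV$ and $z=\Cb Z\in\Db$ put
\[
e_\lambda(\bt)=\ebf\Bigl(\sum_{j=0}^dQ_j(\lambda)\tau_j\Bigr),\qquad
R(\lambda,z)=-Q(\lambda_z)=\frac{|(\lambda,Z)|^2}{|(Z,\bar Z)|}.
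\]
The quadratic form $Q+2R(\cdot,z)$ is positive definite.

The lattice $M=L\oplus P$ has $M'/M=L'/L$ and $\rho_M=\rho_L$. Let $\varphi:\tV\otimes\hat\Zb\to\Cb[L'/L]$ take the value $\phi_\mu$ on the coset $\mu+\hat M$ and vanish outside $\hat M'$. For an element $\xi=\sum n_i[g_i]$ of the group ring $\Zb[\Gb(\hat\Qb)]$, put $\varphi_\xi(x)=\sum n_i\varphi(g_i^{-1}x)$. We always assume that $\xi$ has degree $\sum n_i=0$. Then
\begin{equation}\label{eq:vanish}
\varphi_\xi(g^{-1}y)=0\qquad\text{for all }y\in V_0,\ g\in\Gb(\hat\Qb).
\end{equation}
For $(z,g)\in\Db\times\Gb(\hat\Qb)$ and a vector $\zeta\in Y\otimes_F\Cb$ orthogonal to the plane $z$, define
\begin{align*}
\vartheta(\bt)&=\sum_I(-1)^{|I|}\sum_{x\in P_I}e_x(\bt),\\
\Theta_\xi(\bt,z,g)&=\sum_{\lambda\in\tV}\varphi_\xi(g^{-1}\lambda)\,v_1^{-1}e^{-4\pi v_1R(\lambda,z)}e_\lambda(\bt),\\
\Theta^\zeta_\xi(\bt,z,g)&=\sum_{\lambda\in\tV}\varphi_\xi(g^{-1}\lambda)\bigl((\zeta,\bar\zeta)-4\pi v_1|(\lambda,\zeta)|^2\bigr)e^{-4\pi v_1R(\lambda,z)}e_\lambda(\bt).
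\end{align*}
As a function of $(z,g)$, the series $\Theta_\xi$ descends to $X_K$ whenever $K$ fixes $\varphi_\xi$. With $k:=(\frac n2+1-d,25,\dots,25)$, we have:
\begin{equation}\label{eq:weights}
\vartheta\text{ has weight }(0,24,\dots,24),\qquad
\Theta_\xi\,d\bar\tau_1\text{ and }\Theta_\xi^\zeta\text{ have weight }k.
\end{equation}
This is Poisson summation as in \cite[Theorem 4.1]{Bor98}. Each summand is a product over the $d+1$ pieces of $\tV_\Rb$. Its Fourier transform is computed factor by factor, so each factor may keep its own variable $\tau_j$. For $j\neq1$ the factor is a holomorphic Gaussian. For $j=1$, the factor in $v_1^2\Theta_\xi$ is Siegel's Gaussian, of weight $23$. The factor in $\Theta^\zeta_\xi$ is the Kudla--Millson function, of weight $25$. It is $-4\pi v_1$ times the function that \cite[\S4]{Bor98} attaches to the polynomial $|(\lambda,\zeta)|^2$ of degree $(2,0)$.

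The next identity is \cite[Theorem 4.4]{BF04} in coordinates. Normalize $(Z,\bar Z)=-1$, and let $z_t$ be the line spanned by the isotropic vector $Z_t=Z+t\zeta+t^2Q(\zeta)\bar Z$. As $\zeta$ varies, these holomorphic curves realize all tangent vectors at $z$.

\begin{lemma}\label{lemma:KM}
We have $\partial_t\partial_{\bar t}\,\Theta_\xi(\bt,z_t,g)|_{t=0}=-2i\,\partial_{\bar\tau_1}\Theta_\xi^\zeta(\bt,z,g)$.
\end{lemma}

\begin{proof}
Put $a=(\zeta,\bar\zeta)$, $b=|(\lambda,\zeta)|^2$ and $R=R(\lambda,z_t)$. Since $(Z_t,\bar Z_t)=-1+a|t|^2+O(|t|^4)$, at $t=0$ we have $|\partial_tR|^2=bR$ and $\partial_t\partial_{\bar t}R=b+aR$. Hence at $t=0$,
\[
\partial_t\partial_{\bar t}\bigl(v_1^{-1}e^{-4\pi v_1R}\bigr)
=\bigl(16\pi^2v_1bR-4\pi b-4\pi aR\bigr)e^{-4\pi v_1R}
=\partial_{v_1}\bigl((a-4\pi v_1b)e^{-4\pi v_1R}\bigr).
\]
The operator $-2i\partial_{\bar\tau_1}$ kills $e_\lambda$ and acts as $\partial_{v_1}$ on functions of $v_1$.
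\end{proof}

For $h\in\hat E^\times$ we have $hs_I\hat M=h\hat L\oplus\hat P_I$. So for $\xi_0:=\prod_{i=1}^{2d}(1-[s_i])$, the kernel factors at the CM points:
\begin{equation}\label{eq:split}
\begin{split}
\Theta_{\xi_0}(\bt,z_0,h)&=\vartheta(\bt)\,v_1^{-1}\theta_h(\bt),\\
\theta_h(\bt)&:=\sum_{\lambda\in V}\varphi(h^{-1}\lambda)\,\ebf\Bigl(Q_1(\lambda)\bar\tau_1+\sum_{j\ne1}Q_j(\lambda)\tau_j\Bigr).
\end{split}
\end{equation}

\subsection{Higher Green Function}
The function $\Theta_L:=v\,\theta_h|_\Hb$ is the usual Siegel theta function of $L$ at $(z_0,h)$, of weight $n/2-1$. Let $\delta_\ell=D-\ell/(4\pi v)$ be the Maass--Shimura operator, and put $\delta^r_\ell=\delta_{\ell+2r-2}\circ\dots\circ\delta_\ell$. Under \eqref{eq:proper}, the standard integral representation of \eqref{eq:green} reads
\begin{equation}\label{eq:integral}
\begin{split}
\Phi^r_L(z_0,h,f)&=2(-1)^r\lim_{T\to\infty}\int_{\Fc_T}\langle\delta^r_{1-n/2-2r}f,\Theta_L\rangle\frac{du\,dv}{v^2}\\
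&=2\lim_{T\to\infty}\int_{\Fc_T}\langle f,\delta^r_{n/2-1}\Theta_L\rangle\frac{du\,dv}{v^2}.
\end{split}
\end{equation}
The first line comes from unfolding Poincar\'e series; see \cite[Chapter 2]{Br02} and \cite[\S\S4--5]{BEY21}.\footnote{Normalizations in the literature differ by the factor $2$, which does not affect the theorems.} The second follows by partial integration, with boundary terms $O(1/T)$.

\begin{lemma}\label{lemma:green}
Under \eqref{eq:proper}, we have
\[
\Phi^r_L(z_0,h,f)=2\lim_{T\to\infty}\int_{\Fc_T}\bigl\langle f,\Cc_1\bigl(\Theta_{\xi_0}(\cdot,z_0,h)/\vartheta\bigr)\bigr\rangle\,du\,dv .
\]
\end{lemma}

\begin{proof}
We have $D_1\theta_h=0$ and $D_1^sv_1^{-1}=s!\,(4\pi v_1)^{-s}v_1^{-1}$. Therefore
\[
\Cc_1(v_1^{-1}\theta_h)=\frac1v\sum_{s=0}^r\binom rs\frac{\Gamma(n/2+r)}{\Gamma(n/2+r-s)}\,\frac{D^{r-s}(\theta_h|_\Hb)}{(-4\pi v)^{s}}
=\frac1v\,\delta^r_{n/2}(\theta_h|_\Hb),
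\]
by the usual expansion of $\delta_\ell^r$ \cite[\S5.2]{Zagier}. Since $\delta_{\ell-1}(vA)=v\,\delta_\ell A$, this equals $v^{-2}\delta^r_{n/2-1}\Theta_L$. Now apply \eqref{eq:split} and \eqref{eq:integral}.
\end{proof}

\section{Pluriharmonic Theta Lifts and Algebraicity of their Values}\label{sec:lift}

\subsection{A Differential Operator}
By Lemma \ref{lemma:lattice}, $\vartheta|_\Hb=(720\Delta)^{2d}$. So $1/\vartheta$ is holomorphic near the diagonal. Fix $\beta\in F$ and define
\begin{equation}\label{eq:D}
\Dc A=\Dc^\beta A:=\sum_{j=1}^d\beta^{(j)}\langle f,\Cc_j(A/\vartheta)\rangle .
\end{equation}
The sum over $j$ serves to make the multiplicities below rational. By \eqref{eq:cov} and \eqref{eq:weights}, the scalar function $\Dc\Theta^\zeta_\xi$ has weight $2$ for $\SL_2(\Zb)$. If $A$ is holomorphic in all variables other than $\tau_1$, then
\begin{equation}\label{eq:dbar}
\Dc(\partial_{\bar\tau_1}A)=\partial_{\bar\tau}(\Dc A).
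\end{equation}

For $1\le j\le d$, the series $(D_j^aD^b\vartheta)|_\Hb$ is the $j$-th conjugate of the series
\[
\sum_I(-1)^{|I|}\sum_{x\in P_I}Q_F(x)^aQ(x)^bq^{Q(x)}\in F[[q]].
\]
By the Leibniz rule, we can therefore write
\begin{equation}\label{eq:Dexp}
\Dc A=\sum_{j=1}^d\sum_{a+b\le r}\bigl\langle f^{(j)}_{a,b},(D_j^aD^bA)|_\Hb\bigr\rangle .
\end{equation}
Here $f_{a,b}=\sum_Nf_{a,b}[N]q^N$ is the product of $f$ with an element of $F((q))$, and all its conjugates $f_{a,b}^{(j)}$ converge on $\Hb$. In particular their coefficients are $O(e^{\epsilon|N|})$ for every $\epsilon>0$. Fix $N_0\geq0$ such that all $f_{a,b}[N]$ vanish for $N<-N_0$.

Let $\chi$ be a smooth function on $\Rb_{>0}$. Since $D_1\chi(v_1)=-\chi'(v_1)/4\pi$, equation \eqref{eq:Dexp} gives
\begin{equation}\label{eq:CT}
\int_0^1\Dc\bigl(\varphi_\xi(g^{-1}\lambda)\chi(v_1)e_\lambda\bigr)(u+iv)\,du=\sum_{l=0}^rc_l(\lambda,g)\,\partial_v^l\chi(v),
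\end{equation}
with real numbers $c_l(\lambda,g)$ independent of $\chi$. For $\lambda=y+x\in V_0\oplus Y$, the first of them is
\begin{equation}\label{eq:c0}
c_0(\lambda,g)=\tr_{F/\Qb}\sum_{a+b\le r}Q_F(x)^aQ(\lambda)^b\bigl\langle f_{a,b}[-Q(\lambda)],\varphi_\xi(g^{-1}\lambda)\bigr\rangle\in\Qb .
\end{equation}

\subsection{Regularized Theta Lifts}
For $\xi$ of degree zero, put
\[
\Phi_{\xi,T}(z,g)=\int_{\Fc_T}\Dc\Theta_\xi(\cdot,z,g)\,du\,dv,\qquad
\Phi_\xi=\Phi^\beta_\xi=\lim_{T\to\infty}\Phi_{\xi,T},
\]
wherever the limit exists. These functions are real, because $\tau\mapsto-\bar\tau$ conjugates the integrand.

\begin{lemma}\label{lemma:local}
Fix $(z_*,g)\in\Db\times\Gb(\hat\Qb)$. The set $S$ of all $\lambda\in\tV$ with $\lambda\perp z_*$ and $c_0(\lambda,g)\ne0$ is finite and disjoint from $V_0$. On a neighborhood of $z_*$ the following hold.
\begin{enumerate}
\item The limit
\[
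B(z)=\lim_{T\to\infty}\Bigl(\Phi_{\xi,T}(z,g)-\sum_{\lambda\in S}c_0(\lambda,g)\int_1^Te^{-4\pi vR(\lambda,z)}\frac{dv}v\Bigr)
\]
exists at every point and is smooth.
\item Let $Z(z)$ be a holomorphic generator of the line $z$. Then
\[
\Phi_\xi(z,g)+\sum_{\lambda\in S}c_0(\lambda,g)\log|(\lambda,Z(z))|^2
\]
extends to a smooth pluriharmonic function.
\end{enumerate}
\end{lemma}

\begin{proof}
Call $\lambda$ \emph{relevant} if $\varphi_\xi(g^{-1}\lambda)\ne0$ and $Q(\lambda)\le N_0$. Only relevant vectors contribute to \eqref{eq:CT}. They lie in a lattice, and by \eqref{eq:vanish} none lies in $V_0$. Fix a Euclidean norm on $\tV_\Rb$. As $Q+2R$ is positive definite, there is $C>0$ such that, for relevant $\lambda$ and $z$ near $z_*$,
\begin{equation}\label{eq:bounds}
R(\lambda,z)\ge C\|\lambda\|^2-N_0/2,\qquad c_l(\lambda,g)=O(e^{\epsilon\|\lambda\|^2})\quad\text{for every }\epsilon>0.
\end{equation}
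So only finitely many relevant $\lambda$ are orthogonal to $z_*$. For the others, $R(\lambda,z)$ has a uniform positive lower bound near $z_*$.

(1) The integral over the compact set $\Fc_1$ is smooth in $z$. By \eqref{eq:CT}, the rest of $\Phi_{\xi,T}$ is
\[
\sum_\lambda\sum_{l=0}^rc_l(\lambda,g)\int_1^T\partial_v^l\bigl(v^{-1}e^{-4\pi vR(\lambda,z)}\bigr)\,dv .
\]
By \eqref{eq:bounds}, the sum over the $\lambda$ not orthogonal to $z_*$ converges as $T\to\infty$, uniformly with all its $z$-derivatives. Among the finitely many remaining terms, those with $l\ge1$ are multiples of $[\partial_v^{l-1}(v^{-1}e^{-4\pi vR})]_1^T$. The value at $v=1$ is smooth in $z$, and the value at $v=T$ tends to $0$ for every $R\ge0$. The terms with $l=0$ are the ones we subtracted.

(2) For $x>0$ we have
\begin{equation}\label{eq:E1}
\int_1^\infty e^{-xv}\frac{dv}{v}=-\log x+(\text{an entire function of }x).
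\end{equation}
So the smooth extension exists by (1). It is enough to prove $\partial\bar\partial\Phi_\xi=0$ on the dense open set of points $z$ orthogonal to no relevant vector. Near such a point, $\Phi_{\xi,T}$ converges with all derivatives. By Lemma \ref{lemma:KM} and \eqref{eq:dbar},
\[
\partial_t\partial_{\bar t}\,\Phi_{\xi,T}(z_t,g)\big|_{t=0}
=-2i\int_{\Fc_T}\partial_{\bar\tau}\bigl(\Dc\Theta^\zeta_\xi\bigr)\,du\,dv
=\int_0^1\Dc\Theta^\zeta_\xi(u+iT)\,du .
\]
The last step is Stokes' theorem for the $\SL_2(\Zb)$-invariant form $\Dc\Theta^\zeta_\xi\,d\tau$. By \eqref{eq:CT} and \eqref{eq:bounds}, the right side tends to $0$ as $T\to\infty$. This holds for every $\zeta$, so the Levi form of $\Phi_\xi$ vanishes at $z$.
\end{proof}

\begin{prop}\label{prop:rational}
Let $\xi$ have degree zero and let $K$ fix $\varphi_\xi$. There are $\kappa\in\Nb$ and a rational function $\Psi_\xi$ on $X_K$, defined over $F$, such that $\kappa\Phi_\xi+\log|\Psi_\xi|^2$ is constant on each component of $X_K(\Cb)$, away from a divisor.
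\end{prop}

\begin{proof}
A vector $\lambda=y+x\notin V_0$ is orthogonal to some point of $\Db$ only if $m=Q_F(x)$ is totally positive. Suppose also that $c_0(\lambda,g)\ne0$ for some $g$. Then $Q(y)+\tr m\le N_0$. Since $\varphi_\xi$ has compact support, $y$ and $m$ lie in lattices of $V_0$ and $F$ that do not depend on $g$. So only finitely many pairs $(y,m)$ occur. For each of them, \eqref{eq:c0} shows that $c_0(y+x,g)=\varphi_{y,m}(g^{-1}x)$ for a $K$-invariant, $\Qb$-valued Schwartz function $\varphi_{y,m}$. Choose $\kappa$ so that all $\kappa\varphi_{y,m}$ are $\Zb$-valued. By (S3), the divisor
\[
\mathcal Z=\sum_{(y,m)}Z(m,\kappa\varphi_{y,m})
\]
is defined over $F$.

Consider a component $\Gamma\backslash\Db^+$. By Lemma \ref{lemma:local}(2), we can locally write $\kappa\Phi_\xi=-\log|\Psi_0|^2$, where $\Psi_0$ is meromorphic with divisor $\mathcal Z$. Such a function is unique up to a constant of modulus $1$. Since $\Db^+$ is simply connected, $\Psi_0$ exists on all of $\Db^+$, and it transforms under $\Gamma$ by a character. By (S5), this character has finite order. After replacing $\kappa$ by a multiple and using (S5) again, we obtain a rational function $\Psi_0$ on $X_{K,\Cb}$ with divisor $\mathcal Z$ and $\kappa\Phi_\xi=-\log|\Psi_0|^2$.

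Let $\mathcal L=H^0(X_K,\mathcal O(-\mathcal Z))$, computed on the model over $F$. By flat base change and (S5), $\mathcal L\otimes_F\Cb$ consists of the products of $\Psi_0$ with locally constant functions. So the elements of $\mathcal L$ that vanish on a given component form a proper $F$-subspace. Take $\Psi_\xi\in\mathcal L$ outside these finitely many subspaces.
\end{proof}

\subsection{Algebraicity Result}

\begin{prop}\label{prop:CM}
Assume \eqref{eq:proper}, and let $\beta\in F$. The limit $\Phi^\beta_{\xi_0}(z_0,h)$ exists for all $h\in\hat E^\times$. There are $\kappa\in\Nb$ and a non-zero $\alpha\in E^\ab$, independent of $h$, such that
\[
\kappa\,\Phi^\beta_{\xi_0}(z_0,h)=\log|\sigma_h(\alpha)|.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the constants cancel.} The element $\eta=\prod_{i=2}^{2d}(1-[s_i])$ has degree zero, and
\[
\Phi_{\xi_0}(z,g)=\Phi_\eta(z,g)-\Phi_\eta(z,gs_1).
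\]
Apply Proposition \ref{prop:rational} to $\eta$, and put $\Psi(z,g)=\Psi_\eta(z,g)/\Psi_\eta(z,gs_1)$. By (S2), the constants of that proposition are the same at $[z,g]$ and $[z,gs_1]$. Hence
\begin{equation}\label{eq:exact}
\kappa\,\Phi_{\xi_0}=-\log|\Psi|^2
\end{equation}
on a dense open set, and by continuity on every open set where $\Phi_{\xi_0}$ is smooth. Replace $K$ by $K\cap s_1Ks_1^{-1}$. By (S1), $\Psi$ is then a rational function on $X_K$ defined over $F$.

\emph{Step 2: the multiplicities at $z_0$ add up to zero.} Apply Lemma \ref{lemma:local} to $\xi_0$ at $(z_0,h)$, and write $B_h$ for the function $B$. The idele $h$ fixes $\tV\cap z_0^\perp=V_0\oplus U$ pointwise. So the set $S$ and the numbers $c_\lambda:=c_0(\lambda,h)$ for $\lambda\in S$ do not depend on $h$. We have
\[
\sum_{\lambda\in V_0\oplus U}\varphi_{\xi_0}(\lambda)e_\lambda=\vartheta\cdot\sum_{y\in V_0\cap L'}\phi_y\,e_y,
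\qquad \Cc_je_y=Q(y)^rq^{Q(y)}.
\]
Apply $\Dc$ to the first identity and use \eqref{eq:CT} with $\chi=1$. By \eqref{eq:proper} and $r\ge1$, we get
\begin{equation}\label{eq:sum0}
\sum_{\lambda\in S}c_\lambda=\tr(\beta)\sum_{y\in V_0\cap L'}c(-Q(y),y)\,Q(y)^r=0 .
\end{equation}
Lemma \ref{lemma:local}(1) now shows that $\Phi_{\xi_0}(z_0,h)$ exists and equals $B_h(z_0)$.

\emph{Step 3: restriction to a curve.} Every $\lambda\in S$ has a non-zero component in $U$. Choose a non-zero $w\in U$ that is $F$-orthogonal to none of these components. The orthogonal projection of $\lambda$ to $Fw$ is then $b_\lambda w$ with $b_\lambda\in F^\times$.

Let $C\to X_K$ be the Shimura curve attached to $W\oplus Fw$, with domain $\Db_C\subset\Db$. It contains the points $[z_0,h]$. For $z\in\Db_C$ and $\lambda\in S$ we have $R(\lambda,z)=b_\lambda^2R(w,z)$. Moreover $R(w,z)>0$ for $z\ne z_0$ near $z_0$ in $\Db_C$, so \eqref{eq:exact} holds at $(z,h)$. Let $z\to z_0$ in $\Db_C$. By Lemma \ref{lemma:local}(1), \eqref{eq:E1} and \eqref{eq:sum0},
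\begin{equation}\label{eq:limit}
-\frac1\kappa\log|\Psi(z,h)|^2=\Phi_{\xi_0}(z,h)\longrightarrow B_h(z_0)-\sum_{\lambda\in S}c_\lambda\log b_\lambda^2 .
\end{equation}

Let $C'$ be the union of the components of $C$ that are not mapped into the support of the divisor of $\Psi$. By (S1), both $C'$ and the pullback $\psi$ of $\Psi$ to $C'$ are defined over $F$. By \eqref{eq:limit}, each $[z_0,h]$ lies on $C'$ and is neither a zero nor a pole of $\psi$. By (S4) for $C$, we have $\psi([z_0,1])\in E^\ab$ and $\psi([z_0,h])=\sigma_h(\psi([z_0,1]))$.

After replacing $\kappa$ by a multiple and $\Psi$ by the corresponding power, all $\kappa c_\lambda$ are integers. Since $\sigma_h$ fixes $F$, Step 2 and \eqref{eq:limit} give the proposition with
\[
\alpha=\psi([z_0,1])^{-2}\prod_{\lambda\in S}b_\lambda^{2\kappa c_\lambda}.\qedhere
\]
\end{proof}

\section{Proofs of Theorems}\label{sec:pfs}

We absorb rational factors, without further comment, by changing $\kappa$ and taking integral powers of the algebraic numbers.

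\subsection{Proof of Theorem \ref{thm:main}}
Let $\beta_1,\dots,\beta_d$ be the basis dual to $\omega_1,\dots,\omega_d$ under the trace form. Then $\sum_i\omega_i\beta_i^{(j)}$ is $1$ for $j=1$ and $0$ otherwise. By \eqref{eq:D},
\[
\sum_{i=1}^d\omega_i\,\Dc^{\beta_i}A=\langle f,\Cc_1(A/\vartheta)\rangle .
\]
Lemma \ref{lemma:green} therefore gives
\[
\Phi^r_L(z_0,h,f)=2\sum_{i=1}^d\omega_i\,\Phi^{\beta_i}_{\xi_0}(z_0,h),
\]
and the first claim follows from Proposition \ref{prop:CM}.

If $n=d=2$, then $V_0=0$ and nothing depends on $\tau_0$. On such functions, \eqref{eq:RC} gives $\Cc_2=(-1)^r\Cc_1$. Take $\beta=D_F^{-r/2}$, so that $\beta^{(2)}=(-1)^r\beta$. Then $\Dc^\beta A=2\beta\langle f,\Cc_1(A/\vartheta)\rangle$. Hence $\Phi^r_L(z_0,h,f)=D_F^{r/2}\,\Phi^\beta_{\xi_0}(z_0,h)$, and Proposition \ref{prop:CM} gives the second claim. \qed

\subsection{Proof of Theorem \ref{thm:diff}}
Let $\Phi^*(h,f)$ be the series \eqref{eq:green} at $(z_0,h)$ with the terms $\lambda\in V_0$ omitted. The difference in the theorem is $\Phi^*(h,f)-\Phi^*(h',f)$. The function $\Phi^*(\cdot,f)$ is invariant under $E^\times$ and under an open subgroup of $\hat E^\times$. So it factors through a finite quotient group. Let $t_1,\dots,t_N\in\hat E^\times$ represent the elements of this group.

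View $f(\tau)$ as a function on $\hat V$ supported on $\hat L'$. In this way $f$ is also a modular form for every sublattice of finite index in $L$, with the same series \eqref{eq:green}. The translate $f_i(\tau,x)=f(\tau,t_i^{-1}x)$ is a form for $V\cap t_i\hat L$, and $\Phi^*(h,f_i)=\Phi^*(ht_i,f)$. So
\[
f^\circ=f-\frac1N\sum_{i=1}^Nf_i
\]
is a form with rational coefficients for a common sublattice $L^\circ$. It satisfies \eqref{eq:proper}, because the $t_i$ fix $V_0$ pointwise. Moreover
\[
\Phi^r_{L^\circ}(z_0,h,f^\circ)=\Phi^*(h,f)-\frac1N\sum_{i=1}^N\Phi^*(ht_i,f),
\]
and the last sum does not depend on $h$. Apply Theorem \ref{thm:main} to $f^\circ$ at $h$ and $h'$, and subtract. \qed

\subsection{Proof of Theorem \ref{thm:GZ}}
Take $(V,Q)=(M_2(\Qb),\det)$ and $L=M_2(\Zb)$. The surface $(\SL_2(\Zb)\backslash\Hb)^2$, with coordinates $j(z_1)$ and $j(z_2)$, is the canonical model of the Shimura variety of $\GSpin_V$ at full level. If $z_0$ is the plane corresponding to $(z_1,z_2)$, then $\Phi^r_L(z_0,1,f)=-2G_{r+1,f}(z_1,z_2)$; see \cite[\S\S1.2, 6]{BEY21}.

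Put $E_i=\Qb(\sqrt{d_i})$, and embed it in $M_2(\Qb)$ so that $E_i^\times$ fixes $z_i$. The rule $(a\otimes b)\lambda=a\lambda\bar b$ makes $V$ a free module of rank one over $E_1\otimes E_2$. The adjoint of $a\otimes b$ is $\bar a\otimes\bar b$. The plane $z_0$ is stable under $E_1\otimes E_2\otimes\Rb\cong\Cb\times\Cb$, so it is one of the two corresponding summands of $V_\Rb$. There are two cases.
\begin{itemize}
\item If $E_1\ne E_2$, then $E_1\otimes E_2\cong E$. So $V\cong E$ with $Q(x)=\tr_{F/\Qb}(\nu x\bar x)$, where $F=\Qb(\sqrt{d_1d_2})$ and $\nu\in F^\times$. We take $W=V$, and $n=d=2$.
\item If $E_1=E_2$, then $E_1\otimes E_2\cong E\times E$, and $z_0$ is a rational plane. We take $W=V\cap z_0$ and $F=\Qb$. Here $(d_1d_2)^{r/2}$ is rational.
\end{itemize}
In both cases the CM field of $W$ is $E$, and \eqref{eq:proper} says that $G_{r+1,f}$ is defined at $(z_1,z_2)$.

The function $\Phi^r_L$ descends to the Shimura variety of $\SO_V$, to which our surface maps over $\Qb$. The special point $z_0$ of that variety comes from the torus $\Res_{F/\Qb}\GSpin_W$, so the reciprocity law (S4) holds there too. Hence
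\[
\Phi^r_L(z_0,h,f)=-2\,G_{r+1,f}(z_1^{\sigma_h},z_2^{\sigma_h}).
\]
Every element of $\Gal(E^\ab/E)$ has the form $\sigma_h$. So Theorem \ref{thm:main} provides $\kappa\in\Nb$ and $\alpha\in E^\ab$ with
\[
\kappa\,(d_1d_2)^{r/2}G_{r+1,f}(z_1^\sigma,z_2^\sigma)=\log|\sigma(\alpha)|\qquad\text{for all }\sigma\in\Gal(E^\ab/E).
\]

The left side depends only on the restriction of $\sigma$ to $H=E(j(z_1),j(z_2))$. Replace $\alpha$ by its norm from $H(\alpha)$ to $H$, and $\kappa$ by $[H(\alpha):H]\,\kappa$. The identity still holds, and now $\alpha\in H^\times$. The group $\Gal(H/E)$ acts freely on the orbit of $(z_1,z_2)$, so we may define $\alpha(z_1^\sigma,z_2^\sigma)=\sigma(\alpha)$. There are finitely many orbits of discriminants $(d_1,d_2)$, so one $\kappa$ serves for all of them. \qed

\end{document}
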